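# The class of the locus of Jacobians, modulo tautological classes and special subvarieties

Claude

*Autonomous unpublished manuscript*

This note is about the part of the class of the locus of Jacobians that Faber's algorithm does not see. Let $[\mathcal J_g]$ be the push-forward of the fundamental class of the moduli space of curves of compact type to the moduli space $\mathcal A_g$ of principally polarized abelian varieties. Faber [Fa, §4] showed how to compute the projection of $[\mathcal J_g]$ to the tautological ring, which is generated by the Chern classes $\lambda_i$ of the Hodge bundle $\mathbb E$. He expected the class to differ from its projection for large $g$, and left this open. The question is asked again in [CMOP, Question C] and [Dr, Question 3]. We answer it in cohomology for every genus, and we show that in general even Shimura subvarieties do not account for the difference.

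**Theorem 1.** *Let $g=7$ or $g\ge 9$, and let $Z\subset\mathcal A_g$ be any finite union of proper special (Shimura) subvarieties. The restriction of $[\mathcal J_g]$ to $H^*(\mathcal A_g-Z,\mathbb Q)$ is not a polynomial in the $\lambda_i$.*

**Theorem 2.** *The class $[\mathcal J_g]\in H^*(\mathcal A_g,\mathbb Q)$ is tautological if and only if $g\le5$. For $g=6$ it becomes tautological on the complement of $\mathcal A_1\times\mathcal A_5$.*

The negative statements hold a fortiori in the Chow ring. The only genus in which we do not decide the question of Theorem 1 is $g=8$.

Non-tautological cycles on $\mathcal A_g$ were found by Canning, Oprea and Pandharipande [COP] and by Iribar López [IL]. They are Noether–Lefschetz cycles, governed by cusp forms of weight $2g$ (see [GGI]). Theorem 1 gives a class of a different kind: its genera are exactly those with a non-zero cusp form of weight $2g-2$. The work closest to our method is [CDF], which intersects $[\mathcal J_g]$ with product loci by means of stable maps.

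After describing the boundary in §1, we construct in §2 a compactly supported class $\xi$ of degree $3g-3$ that is orthogonal to the tautological ring. In §3 we show that it vanishes on special subvarieties. In §4 we evaluate it on the Jacobian locus:
$$\int_{\overline{\mathcal M}_g}\xi=\frac{g}{432\,(2g-4)!}\Big(2g-16+12B_{2g-4}-(2g-2)\frac{B_{2g-4}}{B_{2g-2}}\Big).\tag{0}$$
Here the $B_k$ are the Bernoulli numbers. The theorems are deduced in §5.

## §1. Tautological classes and the boundary.

We work over $\mathbb C$, with moduli stacks and rational cohomology. A class in $H^{2k}$ has *degree* $k$. The letter $\Lambda$ always denotes a polynomial in the $\lambda_i$.

Let $\overline{\mathcal A}_g$ be a smooth toroidal compactification obtained from the perfect cone compactification without subdividing any basic cone. The cones attached to graphs are basic perfect cones, so the Torelli map extends to $t:\overline{\mathcal M}_g\to\overline{\mathcal A}_g$ [AB]. The class $[\mathcal J_g]$ is the restriction of $t_*1$, which is twice the class used in [Fa].

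The fan induces compactifications $\overline{\mathcal A}_n$ for $n<g$. Fix an elliptic curve $E$. Taking the product with $E$ defines maps $\iota:\overline{\mathcal A}_{n-1}\to\overline{\mathcal A}_n$. They preserve the $\lambda_i$ and are transversal to the boundary strata.

By [vdG], the tautological ring of $\overline{\mathcal A}_n$ is defined by Mumford's relation $c(\mathbb E)c(\mathbb E^\vee)=1$. It has a perfect pairing, and $\int\lambda_1\cdots\lambda_n=\prod_{i\le n}|B_{2i}|/4i$. Its quotient by $\lambda_n$ is the tautological ring of both $\mathcal A_n$ and $\overline{\mathcal A}_{n-1}$. Hence
$$\int_{\overline{\mathcal A}_{n-1}}\Lambda=\frac{4n}{|B_{2n}|}\int_{\overline{\mathcal A}_n}\lambda_n\Lambda.\tag{1.1}$$

We use two results of Deligne [De 1, 8.2.7–8]. Let a closed subset $W\subset\overline{\mathcal A}_n$ be covered by finitely many smooth projective varieties $W_i$. A class vanishes on $W$ if and only if it vanishes on each $W_i$. A class vanishes on the complement of $W$ if and only if it is a sum of push-forwards from the $W_i$.

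Let $D_r\subset\overline{\mathcal A}_n$ be the locus of torus rank at least $r$. We say that a class has *depth* $\le r$ if it vanishes on $D_{r+1}$, that is, if it lifts to a class with compact support in the complement of $D_{r+1}$. The map $\iota_*$ preserves this property.

Over a smooth projective variety with generic torus rank $r$, the generic torus extends to a subtorus of the semi-abelian scheme [FC, I.2]. So, after an alteration, $\mathbb E$ has a trivial quotient of rank $r$. Thus $\lambda_{n-r}$ has depth $\le r$, which is the vanishing theorem of [CMOP]. By Mumford's relation, every $\Lambda$ of degree $>\binom{n-r+1}2$ vanishes on $D_r$.

Let $\mathcal X_h^r$ be the $r$-th fibre power of the universal abelian variety over $\mathcal A_h$. Let $\theta_{ij}$ be the pull-back of the Poincaré class by the $i$-th and $j$-th projections. For $r=1,2$, the locus $D_r-D_{r+1}$ has a finite cover $P_r$, where $P_1=\mathcal X_{n-1}$ and $P_2$ is a $\mathbb P^1$-bundle over $\mathcal X_{n-2}^2$ [FC, IV]. Let $\beta_r$ be the class of the closure of this locus, and put $\beta_0=1$. Then $\beta_r$ has degree $r$, and
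$$\beta_r|_{P_r}=(-1)^r\det(\theta_{ij}).\tag{1.2}$$
Indeed, the matrix entries of a quadratic form, viewed as linear functions on the cones, correspond to the classes $-\theta_{ij}$. On the cone of forms $ax^2+by^2+c(x-y)^2$, the class $\beta_2$ corresponds to $ab+bc+ca$, which is the determinant.

A class on a smooth space is *pure* if it extends to a smooth compactification. By Deligne's results and Poincaré duality, a class of depth $\le r$ has depth $\le r-1$ if and only if its integral over $P_r$ against every pure class is zero. These integrals do not depend on the choice of compactly supported lift.

Finally we record two facts about degrees on $\overline{\mathcal A}_n$ (compare [EGH]).

**(A)** A class of degree $<n$ supported on $D_1$, or of degree $<2n-1$ supported on $D_2$, is orthogonal to every $\Lambda$.

**(B)** For $0<k<2n-1$, the integral $\int\beta_1^k\Lambda$ vanishes unless $k=n$. For $k=n$ it is a constant times $\int_{\overline{\mathcal A}_{n-1}}\Lambda$.

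Fact (A) restates the vanishing of $\Lambda$ on $D_r$. For $k>n$ the class $\beta_1^k$ is supported on $D_2$, because $\theta_{11}^n=0$ on $\mathcal X_{n-1}$. So (B) follows from (A) when $k\ne n$, and from integration over the fibres of $\mathcal X_{n-1}$ when $k=n$.

## §2. The construction of the test class.

The idea is that taking the product with $E$ lowers the depth of a class by one, up to tautological corrections. We also write $\iota:\mathcal X_{h-1}^r\to\mathcal X_h^r$ for the product with $(E,0)$.

**Lemma 1.** *Let $h\ge2$, and let $\alpha$ be a pure class on $\mathcal X_h^r$. There is a polynomial $\alpha_0$ in the $\lambda_i$ and $\theta_{ij}$ such that $\iota^*\alpha=\iota^*\alpha_0$, and such that $\int\lambda_hq\,\alpha=\int\lambda_hq\,\alpha_0$ for every polynomial $q$ in the $\lambda_i$ and $\theta_{ij}$.*

*Proof.* Put $\Gamma=Sp_{2h}(\mathbb Z)$ and $V=\mathbb Q^{2h}$. Multiplication by integers splits the Leray spectral sequence:
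$$H^*(\mathcal X_h^r)=H^*\big(\Gamma,\wedge^*(V^{\oplus r})\big).$$
The invariants in $\wedge^*(V^{\oplus r})$ are the polynomials in the $\theta_{ij}$. So $\alpha$ is a sum of terms $q(\theta)\gamma$, with $\gamma$ pure on $\mathcal A_h$, and of terms with coefficients in non-trivial irreducible representations $V'$. Let $M=Sp_{2h-2}$. Let $U$ be the unipotent radical of a parabolic subgroup with Levi factor $\mathbb G_m\times M$, and let $\mathfrak u$ be its Lie algebra.

Terms of the second kind have zero fibre integral against every $q(\theta)$. They are also killed by $\iota^*$. Indeed, by the theorem of van Est and Nomizu, $H^*(M(\mathbb Z)\ltimes U(\mathbb Z),V')$ is the hypercohomology of $M(\mathbb Z)$ with coefficients in the complex
$$V'\to V'\otimes\mathfrak u^\vee\to\cdots,$$
and restriction to $M(\mathbb Z)$ is induced by projection to the first term. A restricted class is therefore killed by the map induced by the first differential. As representations of $M$ are semisimple, the class lies in $H^*(M(\mathbb Z),V'^{\,U})$. The same holds for the opposite group $U^-$, and $V'^{\,U}\cap V'^{\,U^-}=0$.

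It remains to treat a pure class $\gamma$ on $\mathcal A_h$. By the decomposition theorem, $\gamma$ comes from the intersection cohomology of the Satake compactification. By [Lo], [SS] it is therefore represented by an $L^2$ harmonic form. These forms make up a finite-dimensional space, on which the Hecke operators, normalized to fix constants, have norm at most 1.

Let $T_p$ be the normalized operator of $d_p=(p,1)\in\mathbb G_m\times M$, for $p$ prime. By [COU, Theorem 1.1], the norm of $T_p$ on the orthogonal complement of the constants in $L^2(\Gamma\backslash Sp_{2h}(\mathbb R))$ tends to zero as $p\to\infty$. So $T_p\gamma$ converges to the class $\gamma_0$ of an invariant form, which is tautological. Isogenies preserve $\mathbb E$, so $\int\lambda_h\Lambda\,T_p\gamma=\int\lambda_h\Lambda\gamma$. Hence $\gamma_0$ has the required integrals, and in particular it is rational.

We finish by showing that $\iota^*T_p\gamma\to\iota^*\gamma$. The class $T_p\gamma$ is the average of the translates of $\gamma$ by the $p+p^2+\dots+p^{2h}$ cosets in $\Gamma d_p\Gamma/\Gamma$. Each coset has a representative $udm$ with $u\in U(\mathbb Q)$, $d\in\mathbb Q^*$ and $m\in M(\mathbb Q)$.

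Enlarging a lattice in $U$ does not change rational cohomology. So $U(\mathbb Q)$ acts trivially on the direct limit of the cohomology of the arithmetic subgroups of $MU$. Moreover $d$ centralizes $M$. The translate of $\gamma$ by $udm$ therefore restricts to the translate of $\iota^*\gamma$ by $m$.

Thus $\iota^*T_p\gamma$ is a convex combination of normalized Hecke operators of $M$, applied to the pure class $\iota^*\gamma$. For one choice of sign, $U(\mathbb Z)d_p^{\pm1}\Gamma$ consists of $p^{2h}$ cosets, all with $m=1$. So the identity operator has weight at least $1-1/p$, and the claim follows. ∎

**Lemma 2.** *Let $r\in\{1,2\}$ and $h=n-r\ge2$, and let $\Lambda$ be divisible by $\lambda_{h-1}$. There is a constant $c_{h,r}$ such that*
$$\iota_*\Lambda-(-1)^rc_{h,r}\,\beta_r\lambda_h\Lambda$$
*has depth $\le r-1$ on $\overline{\mathcal A}_n$. Moreover $c_{h,1}=2/|B_{2h}|$.*

*Proof.* Both terms have depth $\le r$. We use (1.2), and for $r=2$ we first integrate over the fibres $\mathbb P^1$. It then suffices to show that
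$$\int_{\mathcal X^r_{h-1}}\Lambda\,\iota^*\alpha=c_{h,r}\int_{\mathcal X^r_h}\det(\theta_{ij})\,\lambda_h\Lambda\,\alpha$$
for all pure $\alpha$. By Lemma 1 we may take $\alpha=\Lambda'q(\theta)$. Each side is then an integral over the base times an integral over a fibre. The integrals over the bases are proportional by (1.1).

The fibre integrals are $SL_r$-invariant functionals of $q$, and they vanish unless $\deg q=r(h-1)$. The only invariant of that degree is $\det^{h-1}$, so they too are proportional. The second is non-zero: integration over the fibre of $\mathcal X_h^r$ is a non-zero invariant functional, so $\int\det^h\ne0$. For $r=1$ the ratio of the fibre integrals is $1/2h$. ∎

From now on put
$$z=\iota_*\iota_*1\in H^{4g-2}(\overline{\mathcal A}_g),\qquad\Theta=\lambda_1^2\lambda_{g-4},\qquad c_0=\frac{16g(g-1)}{|B_{2g}B_{2g-2}|}.$$

**Proposition 3.** *Let $g\ge5$. There are constants $c_1,c_2$ such that*
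$$\xi=\Theta\Big(z-\sum_{r=0}^2c_r\,\beta_r^2\,\lambda_{g-r}\lambda_{g-r-1}\Big)$$
*has depth $0$. This class is orthogonal to every $\Lambda$, and*
$$\int_{\overline{\mathcal M}_g}t^*\xi=\int_{\overline{\mathcal M}_g}\Theta\,t^*z-c_0\int_{\overline{\mathcal M}_g}\lambda_g\lambda_{g-1}\Theta.\tag{2.1}$$

*Proof.* By Lemma 2 there is a constant $c$ such that
$$\eta=\iota_*\Theta-c\,\beta_2\lambda_{g-3}\Theta$$
has depth $\le1$ on $\overline{\mathcal A}_{g-1}$. Apply Lemma 2 also to $\lambda_{g-3}\Theta$, with $n=g$ and $r=2$, and multiply the result by $\beta_2$. This gives $\iota_*(\beta_2\lambda_{g-3}\Theta)=c_{g-2,2}\,\beta_2^2\lambda_{g-2}\lambda_{g-3}\Theta$. So, for a suitable $c_2$,
$$\iota_*\eta=\Theta\,(z-c_2\beta_2^2\lambda_{g-2}\lambda_{g-3}),$$
and this class has depth $\le1$. Since $\lambda_g$ has depth 0, it remains to find $c_1$ such that
$$\int_{\mathcal X_{g-2}}\eta\,\iota^*\alpha=c_1\int_{\mathcal X_{g-1}}\theta_{11}^2\lambda_{g-1}\lambda_{g-2}\Theta\,\alpha\tag{2.2}$$
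for all pure $\alpha$ on $\mathcal X_{g-1}$.

By Lemma 1 we may take $\alpha=\Lambda\theta_{11}^m$. Both sides vanish for $m>g-2$. For $m\le g-2$, the left side is a constant times
$$\int_{\overline{\mathcal A}_{g-1}}\eta\Lambda\beta_1^{m+1}=\int_{\overline{\mathcal A}_{g-2}}\Theta\Lambda\beta_1^{m+1}-c\int_{\overline{\mathcal A}_{g-1}}\beta_2\beta_1^{m+1}\lambda_{g-3}\Theta\Lambda.$$
The last integral vanishes by (A), since $m+3<2g-3$. Since $m+1<2g-5$, fact (B) applies to the other one. It vanishes unless $m=g-3$, and it is then a constant times $\int_{\overline{\mathcal A}_{g-3}}\Theta\Lambda$. By (1.1), the integral on the right of (2.2) has the same form, with a non-zero constant. So $c_1$ exists.

The class $z-c_0\lambda_g\lambda_{g-1}$ is orthogonal to every $\Lambda$ by (1.1). The same holds for $\beta_1^2$ and $\beta_2^2$ by (A).

Finally, for $r=1,2$ the class $t^*\beta_r$ is supported on the image of $\overline{\mathcal M}_{g-r,2r}$. There the $\lambda_i$ are pulled back from $\overline{\mathcal M}_{g-r}$, which has dimension $3g-3-3r$. The polynomial $\lambda_{g-r}\lambda_{g-r-1}\Theta$ has degree $3g-3-2r$, so it vanishes there. This proves (2.1). ∎

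## §3. Special subvarieties.

**Proposition 4.** *Let $g\ge5$, and let $S$ be a smooth projective variety mapping generically finitely onto the closure in $\overline{\mathcal A}_g$ of a proper special subvariety of $\mathcal A_g$. Then $\xi|_S=0$.*

*Proof.* We may replace $S$ by an alteration.

Suppose first that the geometric generic fibre has only scalar endomorphisms. Then the complexified Hodge group acts irreducibly on $H^1$, and its simple factors are Galois conjugate. So $H^1$ is a tensor product of representations of a common dimension $d$, one for each factor. The Hodge decomposition has two weights, so only one factor is non-compact, and $\dim S\le d^2/4$. With two or more factors this gives $\dim S\le g/2$.

With one factor, different from $Sp_{2g}$, Satake's list [De 2, 1.3.9] leaves only $SU(1,m)$ acting on a middle exterior power and $Spin(2,m)$ acting on spinors. Then $\dim S=m\le2g$. In all these cases $\dim S<3g-3$, so $\xi|_S=0$.

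Otherwise we may assume that the semi-abelian scheme over $S$ has a non-scalar endomorphism $\varphi$. We may take it either symmetric for the Rosati involution, or antisymmetric with scalar square. Let $\mathbb V\supset\mathbb E$ be the canonical extension of $H^1_{dR}$, with symplectic form $\omega$. Write $\mathbb V=\mathbb V_1\oplus\mathbb V_2$, where $\mathbb V_1$ is an eigenbundle of $\varphi$ and $\mathbb V_2$ is the sum of the others. Correspondingly $\mathbb E=\mathbb E_1\oplus\mathbb E_2$.

The $\mathbb V_i$ have flat logarithmic connections with nilpotent residues, so their Chern classes vanish [EV, Appendix B]. In the symmetric case they are orthogonal, and $c(\mathbb E_i)c(\mathbb E_i^\vee)=1$. In the antisymmetric case they are Lagrangian, and $c(\mathbb E_1)c(\mathbb E_2^\vee)=1$. We show that each term of $\xi$ vanishes on $S$.

*The class $z$.* Let $a$ be a non-zero invariant form on $E$. Near each branch of the image of $\iota$, it extends to a flat, nowhere vanishing section of $\mathbb V$. The branch is the transversal zero locus of the image $s(a)$ of $a$ in $\mathbb V/\mathbb E=\mathbb E^\vee$. In terms of period matrices,
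$$s(a)=(\tau_{11}-\tau_E,\tau_{12},\dots,\tau_{1g}).$$
The second copy of $E$ gives a flat section $a'$ in the same way, and $s(a')$ is a section of the subbundle $a^\perp\subset\mathbb E^\vee$.

So $z|_S$ is obtained by intersecting two normal cones, successively, with the zero sections of $\mathbb E^\vee$ and of $a^\perp$. If such a cone lies in a subbundle, the result is divisible by the top Chern class of the quotient. We work on one connected component of the intersection at a time.

In the antisymmetric case, the function $\omega(a,\varphi a)$ is constant. It is zero where $a\in\mathbb E$, hence identically zero. Its linear term shows that the first cone lies in the kernel of the surjection $\omega(\,\cdot\,,\varphi a):\mathbb E^\vee\to\mathcal O$. The contribution is zero.

In the symmetric case, write $a=a_1+a_2$ and $a'=a_1'+a_2'$. Each summand is either zero or nowhere zero. The constant $\omega(a',a_1)$ vanishes, since both sections lie in $\mathbb E$ on the intersection. If $a_1$ and $a_2$ are both non-zero, the second cone therefore lies in the kernel of the surjection $\omega(\,\cdot\,,a_1):a^\perp\to\mathcal O$, and the contribution is zero.

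If, say, $a_2=0$, the first intersection is divisible by $c_{top}(\mathbb E_2)$. When $a_2'\ne0$, this Chern class vanishes on the second intersection, where $a_2'$ is a nowhere vanishing section of $\mathbb E_2$. When $a_2'=0$, the second intersection contributes another factor $c_{top}(\mathbb E_2)$, and $c_{top}(\mathbb E_2)^2=0$. Hence $z|_S=0$.

*The classes $\beta_r^2\lambda_h\lambda_{h-1}$, with $h=g-r$.* One factor $\beta_r|_S$ is represented by a cycle of torus rank at least $r$. So it suffices to show that $\beta_r\lambda_h\lambda_{h-1}$ vanishes on every smooth projective $W\to S$ of generic torus rank at least $r$. If that rank exceeds $r$, then $\lambda_h=0$.

Otherwise, after an alteration, let $\mathbb K=\mathbb K_1\oplus\mathbb K_2$ be the kernel of $\mathbb E\to\mathcal O^r$. It has rank $h$, and $c(\mathbb K_i)=c(\mathbb E_i)$. In the antisymmetric case, $c(\mathbb K_1)c(\mathbb K_2^\vee)=1$ gives $\lambda_h=0$. In the symmetric case, suppose both $\mathbb K_i$ are non-zero. Then $c_{top}(\mathbb K_i)^2=0$ gives $\lambda_h\lambda_{h-1}=0$.

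Suppose finally that one $\mathbb K_i$ is zero, so that $r>0$. Then some eigenvalue of $\varphi$ occurs on the torus but not on the abelian quotient $B$. So a polynomial in $\varphi$ kills $B$ but not the character group $X$ of the torus. The extension class $X\to B^\vee$ therefore has a non-zero kernel, and $\det(\theta_{ij})=0$. By (1.2), $\beta_r$ vanishes on the part of $W$ where the torus rank is exactly $r$. Since $\lambda_h$ has compact support in that part, $\beta_r\lambda_h=0$. ∎

## §4. The Hodge integrals.

**Proposition 5.** *Let $g\ge4$ and $N=2g-2$. Then*
$$144\int_{\overline{\mathcal M}_g}\Theta\,t^*z=\frac{N(N+2)}{6\,N!}\big(3N^2-8N+14+12(N-1)B_{N-2}\big),\tag{4.1}$$
$$144\,c_0\int_{\overline{\mathcal M}_g}\lambda_g\lambda_{g-1}\Theta=\frac{N(N+2)}{6\,N!}\Big(2N^2+7N+N(N-1)\frac{B_{N-2}}{B_N}\Big).\tag{4.2}$$

Subtracting, we obtain formula (0) from (2.1).

It is easier to begin with a general multiplicative class in place of $\Theta$. Put $b_k=B_k/k!$ and
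$$\Omega=\exp\sum_{k\ \mathrm{odd}}\frac{s_k\,ch_k(\mathbb E)}{b_{k+1}},\qquad R(u)=\exp\Big(-\sum s_ku^k\Big)=\sum R_mu^m,\qquad Y(w)=2\sum\frac{R_mw^{2m+1}}{(2m+1)!!}.$$
We will express both integrals in terms of the series $Y$.

### Reduction to a one-point function.

Let $C$ be a smooth curve of genus $\gamma$ with a line bundle $L$. On the space $\overline{\mathcal M}_{\gamma+h}(C,1)$ of degree one stable maps $\mu:C'\to C$, let $Q_L$ be the bundle of rank $h$ with fibre $H^0(C,R^1\mu_*\mathcal O\otimes L)$. Put
$$I(C,L)=\sum_{h\ge0}(-v^2)^h\int_{[\overline{\mathcal M}_{\gamma+h}(C,1)]^{vir}}c_h(Q_L)\,\Omega.$$

Take $C$ of genus two. Since $\mathcal A_2$ is connected, $z$ is also the class of the map $\overline{\mathcal A}_{g-2}\to\overline{\mathcal A}_g$ given by the product with $J(C)$. We claim that its fibre product with $\overline{\mathcal M}_g$ is $\overline{\mathcal M}_g(C,1)$. For curves of compact type, compare [CDF, §1.6].

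A point of the fibre product is a stable curve $C'$ with $J(C)$ as a polarized direct factor of $\mathrm{Pic}^0(C')$. By Torelli's theorem this identifies a component of $C'$ with $C$. The splitting means that this component meets the rest of $C'$ in separating nodes only. So the point is the same as a map $\mu$ of degree one.

The scheme structures also agree. Written in terms of the abelian quotient and the extension class of $\mathrm{Pic}^0$, the equations of $\overline{\mathcal A}_{g-2}$ say that the homomorphism $\mu^*$ deforms with $C'$. Equivalently, the map $C'\to J(C)$ deforms, up to translation. Every section of $\mu^*N_{C/J(C)}=\mu^*K_C$ comes from a unique translation. So, order by order, a unique translate of the deformed map factors through $C$. This proves the claim.

The normal cone of $\overline{\mathcal M}_g(C,1)$ in $\overline{\mathcal M}_g$ embeds in two bundles. One is the pulled-back normal bundle $\mathcal O^3\oplus Q_{\mathcal O}^{\oplus2}$, and the other is the obstruction bundle, an extension of $Q_T$ by $\mathcal O^3$. By the sequence $0\to T_C\to\mathcal O^2\to K_C\to0$, their total Chern classes differ by the factor $c(Q_K)$.

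The product of the total Chern class of the obstruction bundle with the Segre class of the cone has no terms below the virtual dimension $2g-4$. Hence $t^*z$ is the push-forward of $c_{g-2}(Q_K)\cap[\overline{\mathcal M}_g(C,1)]^{vir}$, and
$$\sum_g(-v^2)^{g-2}\int_{\overline{\mathcal M}_g}\Omega\,t^*z=I(C,K).$$

Next we degenerate the target, as in [BP]. Let $I_{\gamma,d}$ be the series for a curve of genus $\gamma$ relative to one point, with $\deg L=d$. The classes $c_h(Q_L)$ and $\Omega$ are multiplicative, so the degeneration formula [Li] gives
$$I(C,K)=I_{1,1}^2,\qquad I(\mathbb P^1,K)=I_{0,-1}^2,\qquad I(E,\mathcal O)=I_{1,1}I_{0,-1}.$$
The terms of $I(E,\mathcal O)$ with $h>0$ vanish by translation invariance, so $I(E,\mathcal O)=1$. Thus $I(C,K)=I(\mathbb P^1,K)^{-1}$.

On $\mathbb P^1$ we apply virtual localization [GrP], with tangent weights $\pm1/\zeta$. A contracted curve of genus $h$ contributes two Euler classes, one from the obstruction bundle and one from $Q_K$. By Mumford's relation their product is $(-1)^h\zeta^{-2h}$. Therefore $I(\mathbb P^1,K)=\lim_{\zeta\to\infty}\Psi(\zeta)\Psi(-\zeta)$, where
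$$\Psi(\zeta)=1+\sum_{h\ge1}\hbar^h\int_{\overline{\mathcal M}_{h,1}}\frac{\zeta^2\,\Omega}{1-\zeta\psi_1},\qquad\hbar=v^2/\zeta^2.$$

**Lemma 6.** *As a power series in $v$ and the $s_k$, we have $\log\Psi=\zeta A+\rho+O(1/\zeta)$. If $w$ is defined by $Y(w)=v$, then*
$$\partial_v(vA)=\frac{w^2}2,\qquad e^{-2\rho}=\Xi(w)\,\frac{4w^3Y'(w)}{v^3},$$
*where $\Xi$ is a series in $w$ and the $s_k$ with $\partial_{s_1}\log\Xi=-Y(w)^2$.*

It follows that
$$\sum_g(-v^2)^{g-2}\int_{\overline{\mathcal M}_g}\Omega\,t^*z=e^{-2\rho}.\tag{4.3}$$

*Proof.* Introduce the descendant potential
$$F=\sum_{h,m}\frac{\hbar^h}{m!}\int_{\overline{\mathcal M}_{h,m}}\Omega\prod_{i=1}^m\Big(\sum_kt_k\psi_i^k\Big).$$
Put $q_k=t_k-\delta_{k1}$, $\partial_k=\partial/\partial t_k$, and
$$\ell_n=\sum_k\frac{(2k+2n+1)!!}{(2k-1)!!}q_k\partial_{k+n},\qquad m_k=-\sum_iq_i\partial_{i+k}.$$
For $s=0$, Kontsevich's theorem [Ko], in the form of the Virasoro constraints, says that $e^{F/\hbar}$ is annihilated by
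$$\ell_n+\frac\hbar2\sum_{i+j=n-1}(2i+1)!!(2j+1)!!\,\partial_i\partial_j+\frac{\delta_{n,0}}8+\frac{\delta_{n,-1}t_0^2}{2\hbar}\qquad(n\ge-1).$$
Faber's recursion, in the form of [FP, Proposition 2], says that $\partial_{s_k}$ acts on $e^{F/\hbar}$ as $m_k+\frac\hbar2\sum_{i+j=k-1}(-1)^i\partial_i\partial_j$.

Extend $\Psi$ to arbitrary $t_k$ by
$$\Psi=\sum_k\big(\zeta^{k+2}\partial_kF+(-1)^k\zeta^{1-k}q_k\big).$$
Put $\Phi=\log\Psi$ and $\Phi_{ij}=\frac\hbar2(\partial_i\partial_j\Phi+\partial_i\Phi\,\partial_j\Phi)+\partial_iF\,\partial_j\Phi$. Commuting the operator $\sum(\hbar\zeta^{k+2}\partial_k+(-1)^k\zeta^{1-k}q_k)$ with the operators above gives
$$\ell_n\Phi+\sum_{i+j=n-1}(2i+1)!!(2j+1)!!\,\Phi_{ij}+2^{n+1}\zeta^{5/2}\Psi^{-1}\partial_\zeta^{n+1}(\zeta^{-3/2}\Psi)=0\qquad(s=0),\tag{4.4}$$
$$\partial_{s_k}\Phi=m_k\Phi+\sum_{i+j=k-1}(-1)^i\Phi_{ij}-\zeta^{-k}.\tag{4.5}$$
The case $n=-1$ of (4.4) is the string equation and holds for all $s$. The derivative $\partial_\zeta$ is taken with $\hbar$ fixed. In the variables $(\zeta,v)$ it becomes $\partial_\zeta+(v/\zeta)\partial_v$.

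When all $s_k$ and $t_k$ vanish, $\Phi=\zeta v^2/24$. Equations (4.4) and (4.5) determine every other coefficient of $\Phi$, by induction first on the degree in $s$, then in $v$, then in the $t_k$. The same induction shows that $\Phi=O(\zeta)$. So $\Phi=\zeta A+\rho+O(1/\zeta)$.

Now restrict to $t_0=0$. There the genus zero part of $\partial_iF$ vanishes, so $\Phi_{ij}=\frac{v^2}2\partial_iA\,\partial_jA+O(1/\zeta)$. With $x=\partial_v(vA)$, the two leading orders of (4.4) are $\ell_nA=-(2x)^{n+1}$ and, for $n\ge0$,
$$\ell_n\rho+\frac{v^2}2\sum_{i+j=n-1}(2i+1)!!(2j+1)!!\,\partial_iA\,\partial_jA+(n+1)(2x)^n(2v\partial_v\rho-3)+2n(n+1)(2x)^{n-1}v\partial_vx=0.\tag{4.6}$$
For $s=0$ these equations determine $A$, $\partial_0A$ and $\rho$ from the initial values. To write down the solution, put
$$y_q(w)=-2\sum_{k\ge1}\frac{q_kw^{2k-1}}{(2k-1)!!}$$
and define $w$ by $y_q(w)=v$. We claim that
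$$x=\frac{w^2}2,\qquad v\,\partial_kA=\frac{2w^{2k+1}}{(2k+1)!!}\quad(k\ge0),\qquad e^{-2\rho}=\frac{4w^3y_q'(w)}{v^3}.\tag{4.7}$$
For $k\ge1$ the second formula follows by differentiating $vA=\int_0^vx\,dv$. The equations for $A$ are then immediate.

To check (4.6), consider the derivation $\mathcal L=\ell_n+(2n+2)w^{2n}v\partial_v$. From $\ell_ny_q=w^{-1}(w^{2n+2}y_q)'$ we get
$$\mathcal Lw=-w^{2n+1},\qquad\mathcal L\big(y_q'(w)\big)=(4n+3)w^{2n}y_q'+4n(n+1)w^{2n-1}v.$$
Hence $\mathcal L\rho=(n+3)w^{2n}-2n(n+1)w^{2n-1}v/y_q'$. The remaining terms of (4.6) add up to
$$2nw^{2n}-3(n+1)w^{2n}+2n(n+1)w^{2n-1}v/y_q'.$$
The total is zero, which proves (4.7).

For general $s$, define $\tilde q$ by $\sum\tilde q_ku^k=R(u)\sum q_ku^k$, and define $w$ by $y_{\tilde q}(w)=v$. In the coordinates $(\tilde q,w,s)$, the derivation $\partial_{s_k}-m_k$ is simply $\partial_{s_k}$. By (4.5) it kills $A$. The chain rule, and the string equation for $i=0$, then give
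$$v\,\partial_iA=Y_i(w):=2\sum_m\frac{R_mw^{2i+2m+1}}{(2i+2m+1)!!}.$$
So by (4.5) the $s_k$-derivative of $\rho$ in these coordinates is $\frac12\sum_{i+j=k-1}(-1)^iY_iY_j$, which does not involve $\tilde q$. Thus $e^{-2\rho}$ is given by (4.7) with $\tilde q$ in place of $q$, times a factor $\Xi$ that depends only on $w$ and $s$. This factor satisfies $\partial_{s_1}\log\Xi=-Y_0^2$. When all $t_k$ vanish, $y_{\tilde q}=Y_0=Y$. ∎

### The integral with $\lambda_g\lambda_{g-1}$.

The class $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\overline{\mathcal M}_g$. By Mumford's formula for $ch(\mathbb E)$ we may therefore replace $\Omega$ by $\exp\sum s_k\kappa_k$. This class is the sum over $m$ of the push-forwards from $\overline{\mathcal M}_{g,m}$ of $\frac1{m!}\prod_i\psi_i(1-R(\psi_i))$ [KMZ].

For $k_i\ge1$ with $\sum k_i=g-2+m$, Faber's intersection number formula ([GeP], [BS]) is
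$$\int_{\overline{\mathcal M}_{g,m}}\lambda_g\lambda_{g-1}\prod\psi_i^{k_i}=\frac{|B_{2g}|}{2^{2g-1}(2g)!}\cdot\frac{(2g-3+m)!}{\prod(2k_i-1)!!}.$$
Summing the resulting binomial series in $1-Y/2w$, we obtain
$$c_0\int_{\overline{\mathcal M}_g}\lambda_g\lambda_{g-1}\Omega=\frac2{(N+1)|B_N|}\operatorname{Res}_{w=0}\frac{dx}{Y^N},\qquad x=w^2/2.\tag{4.8}$$

### Proof of Proposition 5.

Take $\Omega=c(\mathbb E^\vee)e^{-12\epsilon\lambda_1}$, so that $\partial_\epsilon=-\partial_{s_1}$. In degree $g-2$, the coefficient of $\epsilon^2/2$ in $\Omega$ is $(-1)^g144\,\Theta$.

For $\epsilon=0$, the formula of [FP, Theorem 2] for linear Hodge integrals reads
$$\Psi=\Big(\frac{v/2}{\sinh(v/2)}\Big)^{1-\zeta}.$$
Let $y$ be the series $Y$ for $\epsilon=0$, and use it as a coordinate in place of $w$. Put
$$f=\frac y2\coth\frac y2-1=\sum_{k\ge2}b_ky^k,\qquad f_1=(yf)'=\frac{y^2}4-f^2,\qquad\sigma=2\cosh y-2.$$
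By Lemma 6 we have $y\,dx=f_1\,dy$, and $e^{-2\rho}=\sigma/y^2$ at $\epsilon=0$. The definition of $Y$ gives $\partial_\epsilon Y=\int Y\,dx$. So, modulo $\epsilon^3$,
$$\frac Yy=1+\epsilon f+\frac{\epsilon^2}4\Big(f^2-f+\frac{y^2}{12}\Big),\qquad\frac{dY}{dy}=1+\epsilon f_1+\frac{\epsilon^2}2ff_1,\qquad\frac{\Xi}{\Xi|_{\epsilon=0}}=e^{\epsilon y^2+\epsilon^2y^2f}.$$

The coefficient of $v^{N-2}$ in $e^{-2\rho}$ is the residue of $e^{-2\rho}\,dY/Y^{N-1}$. By Lemma 6 this equals
$$[y^N]\ \sigma\,e^{\epsilon y^2+\epsilon^2y^2f}\Big(\frac{dY}{dy}\Big)^2\Big(\frac yY\Big)^{N+2}.$$
By (4.3), the left side of (4.1) is the coefficient of $\epsilon^2/2$ in this expression, namely
$$[y^N]\,\sigma\Big(y^4+2f_1^2+4y^2f_1-(4N+6)ff_1-(2N+2)y^2f+(N+2)(N+\tfrac52)f^2+\tfrac{N+2}2\big(f-\tfrac{y^2}{12}\big)\Big).$$
With $\chi=f+1$ we have the identities
$$\sigma\chi=y\sinh y,\qquad\sigma\chi^2=y^2(1+\sigma/4),\qquad f_1=2\chi-1-y^2/\sigma,\qquad y^2/\sigma=\chi-y\chi'.$$
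For even $N\ge6$ they give the following values.

| $G$ | $\frac{N!}2\,[y^N]\,\sigma G$ |
|---|---|
| $y^2$ | $N(N-1)$ |
| $y^4$ | $N(N-1)(N-2)(N-3)$ |
| $f$ | $(N-2)/2$ |
| $f^2$ | $(N-1)(N-4)/4$ |
| $y^2f$ | $N(N-1)(N-4)/2$ |
| $y^2f_1$ | $N(N-1)(N-3)$ |
| $ff_1$ | $(N^2-4N+2)/2-\binom N2B_{N-2}$ |
| $f_1^2$ | $N^2-3N+1-(N+1)\binom N2B_{N-2}$ |

Substituting these values proves (4.1).

The residue in (4.8) is $[y^N]f_1(y/Y)^N$. The coefficient of $\epsilon^2/2$ in it is
$$N\,[y^N]\,f_1\Big((N+\tfrac12)f^2+\frac f2-\frac{y^2}{24}\Big).$$
We have $[y^N]f_1f^j=(1+\frac N{j+1})[y^N]f^{j+1}$. The equation $f_1=y^2/4-f^2$ then gives
$$[y^N]f^2=-(N+1)b_N,\qquad[y^N]f^3=\binom{N+2}2b_N+\frac{b_{N-2}}4.$$
So the coefficient equals $\frac1{12}N(N+1)(N+2)\big(N(2N+7)b_N+b_{N-2}\big)$. Since $|B_N|=(-1)^gB_N$, this proves (4.2). ∎

## §5. The class of the locus of Jacobians.

*Proof of Theorem 1.* Suppose that $[\mathcal J_g]$ agrees with some $\Lambda$ on $\mathcal A_g-Z$. Then $t_*1-\Lambda$ is a sum of push-forwards from smooth projective varieties covering the boundary and the closure of $Z$. By Propositions 3 and 4, the class $\xi$ vanishes on each of these and is orthogonal to $\Lambda$. Hence $\int t^*\xi=0$. By (0) this means that
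$$\delta_N=N-14+12B_{N-2}-NB_{N-2}/B_N$$
vanishes for $N=2g-2$. We show that it does not.

For $g=7$ we find $\delta_{12}=1728/691$. If $N\ge16$ is divisible by 4, then $B_{N-2}>0>B_N$, so $\delta_N>0$.

Let $N\ge18$ with $N\equiv2\pmod4$. We have $|B_{16}|>7$, and $|B_{k+2}|>7|B_k|$ for even $k\ge16$. So $B_N>N$, while $B_{N-2}<0$. Hence $\delta_N<N-14-11|B_{N-2}|<0$. ∎

*Proof of Theorem 2.* For $g\le5$, the intersection cohomology of the Satake compactification is the tautological ring [HT, Theorem 17]. So every pure class on $\mathcal A_g$ is tautological. In view of Theorem 1, only $g=6$ and $g=8$ remain.

For $g=6$ put $\Theta'=\lambda_2\lambda_3\lambda_4$ and $p=691$. For $g=8$ put $\Theta'=\lambda_2\lambda_5\lambda_6$ and $p=3617$. In both cases $p$ divides the numerator of $B_{2g}$ exactly once, and $B_{2g-2}$ is a $p$-adic unit. Define
$$\alpha=\iota_*1+\frac2{|B_{2g-2}|}\beta_1\lambda_{g-1}-\frac{4g}{|B_{2g}|}\lambda_g,\qquad\xi'=\Theta'\alpha.$$
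By Lemma 2, $\xi'$ has depth 0. By (1.1) and (A), it is orthogonal to every $\Lambda$.

No stable curve of genus $g$ has an automorphism of order $p$. So the first two terms of $\alpha$ make $p$-integral contributions to $\int t^*\xi'$. It therefore suffices to show that $\int_{\overline{\mathcal M}_g}\lambda_g\Theta'$ is a $p$-adic unit. Then $\int t^*\xi'$ is not $p$-integral, hence not zero, and $[\mathcal J_g]$ is not tautological.

For $g=6$ the integral is $1697/2988969984000$ [Fa, §4], a unit.

For $g=8$ we use the projection of $[\mathcal J_8]$ computed in [CDF, §1.3]. In the basis of square-free monomials, the coefficients that are not $p$-integral are those of $\lambda_2\lambda_6\lambda_7$, $\lambda_3\lambda_5\lambda_7$, $\lambda_1\lambda_2\lambda_5\lambda_7$ and $\lambda_1\lambda_3\lambda_4\lambda_7$. Since $\lambda_8\lambda_7\lambda_6^2=\lambda_8\lambda_7\lambda_6\lambda_5^2=0$, only the last of these pairs non-trivially with $\lambda_8\Theta'$. Its coefficient is $139564449792/(691\cdot3617)$, and the numerator is congruent to $1828$ modulo $p$. As $\int\lambda_1\cdots\lambda_8$ has $p$-adic valuation one, the integral is again a unit.

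It remains to prove the last assertion, for $g=6$. The decomposition theorem gives $H^*(\overline{\mathcal A}_6)=IH^*\oplus K^*$. Here $IH^*$ is the intersection cohomology of the Satake compactification and contains all classes of depth 0, while $K^*$ restricts to zero on $\mathcal A_6$. Both summands are stable under the $\lambda_i$, because these lift to the Satake compactification, with complex coefficients [GoP]. Let $\alpha'$ be the component of $\alpha$ in $IH^{12}$. Then $\xi'=\Theta'\alpha'$.

The class of a point in $\mathcal A_1$ is zero, so $\alpha$ vanishes on $\mathcal A_6$. Hence $\alpha'$ and $\lambda_6$ both lie in the kernel of $IH^{12}\to H^{12}(\mathcal A_6)$. They are independent, since $\xi'$ is non-zero and orthogonal to $\lambda_1\lambda_5$, whereas $\lambda_6\Theta'$ is not orthogonal to it. Now $\dim IH^{12}=6$ [HT, Example 2]. So the pure part of $H^{12}(\mathcal A_6)$ has dimension at most 4, and the tautological classes account for three dimensions.

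The class $\lambda_1[\mathcal A_1\times\mathcal A_5]$ is not tautological, by the same integrality argument as above: the number
$$\int_{\overline{\mathcal A}_1\times\overline{\mathcal A}_5}\lambda_1\lambda_6\Theta'=\frac1{24}\prod_{i\le5}\frac{|B_{2i}|}{4i}$$
is a 691-adic unit. Therefore $[\mathcal J_6]$ is a tautological class plus a multiple of $\lambda_1[\mathcal A_1\times\mathcal A_5]$. ∎

## Final remarks.

The calculation of §4 admits several checks. The right side of (0) vanishes for $g=5$, as Theorem 2 requires. It also vanishes for $g=4,6,8$, the other genera $g\ge4$ without cusp forms of weight $2g-2$. For $g=7$, formula (4.2) gives
$$\int_{\overline{\mathcal M}_7}\lambda_7\lambda_6\lambda_3\lambda_1^2=\frac{22337}{691}\int_{\overline{\mathcal M}_7}\lambda_7\lambda_6\lambda_5,$$
in agreement with the genus 7 class in [Fa]. For $\epsilon=0$, formula (4.3) gives $\int\lambda_{g-2}\,t^*z=2/(2g-2)!$, in agreement with [BOPY].

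The choice of $\Theta$ was suggested by Taïbi's description of the intersection cohomology by Arthur parameters (appendix to [HT]). Lemma 1 is related to the homomorphism property for $[\mathcal A_1\times\mathcal A_{g-1}]$, due to Feusi, Iribar López and Nesterov and reported in [CDF, §1.4]. Its last step is a cohomological version of Zharkovskaya's relation between Hecke operators and the Siegel operator. Hecke operators were first used to study non-tautological cycles on $\mathcal A_g$ in [IL].

The denominators 691 in the projection of $[\mathcal J_8]$ suggest that Theorem 1 also holds for $g=8$. Our test class cannot detect this, and we have not proved it. We also make no claim about $[\mathcal J_5]$ in the Chow ring.
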